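\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd,hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\co}{\colon}
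\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ver}{Ver}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[The conjectures of Beilinson and Parshin in genus one]{The conjectures of Beilinson and Parshin \\ for moduli of pointed curves of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
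We prove the conjectures of Beilinson and Parshin for the moduli stack $\Mb_{1,n}$ over a finite field, for every $n$ and in every characteristic. Its higher Chow groups are torsion and its rational Chow ring is spanned by boundary strata, whereas over the complex numbers that ring is infinite-dimensional for $n\geq 11$. The main point is to show that Frobenius satisfies a polynomial equation modulo rational equivalence. We deduce this from the modularity of the generating series of graphs of isogenies in characteristic $p$, which we prove by applying B\'ezout's theorem to derived spaces of quasimaps to a plane cubic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The higher $K$-groups of a finite field were computed by Quillen \cite{Qui72}, who found them to be finite, and Harder \cite{Har77} showed that those of a smooth projective curve over a finite field are torsion. These results grew into the expectation, due to Beilinson and Parshin, that algebraic cycles with rational coefficients are very simple over a finite field. A smooth projective variety should have no higher Chow groups, and its Chow groups should be detected by intersection numbers.

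The basic approach to these conjectures goes back to Soul\'e \cite{Sou84}. Frobenius acts on motivic cohomology of weight $j$ by $p^j$. Hence a motive has no motivic cohomology if its Frobenius satisfies a polynomial equation with no root of this form. The difficulty is that the equation is needed modulo rational equivalence, while the Weil conjectures supply it only in cohomology. Soul\'e obtained it for motives built from curves. Kahn \cite{Kah03}, building on work of Geisser \cite{Gei98}, proved both conjectures for varieties of abelian type that satisfy the Tate conjecture, and the Tate conjecture for abelian varieties over finite fields has recently been announced \cite{OAIa}.

The moduli stacks $\Mb_{1,n}$ of stable pointed curves of genus one are a natural test case outside this range. For $n\geq 11$ their cohomology involves cusp forms for $\SL_2(\Z)$, whose motives \cite{Sch90} are not known to be of abelian type over finite fields. In characteristic zero, the Chow ring of $\Mb_{1,n}$ is tautological for $n\leq 10$ by Belorousski \cite{Bel98}, and over $\CC$ it is infinite-dimensional for $n\geq 11$ (see \cite[\S 1.1]{CL}). Over smaller fields the conjectures of Beilinson predict much smaller Chow groups. We refer to \cite[\S 1.3]{PS} and \cite[\S 6.2]{CKPPPS} for discussions of such predictions.

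In this paper, we determine all the rational Chow groups and higher Chow groups of $\Mb_{1,n}$ over finite fields.

\subsection{The conjectures}

Let $p$ be a prime and let $k$ be an algebraic extension of $\F_p$. For a variety or Deligne--Mumford stack $X$ over $k$, we write $\Ch^j(X,i)$ for Bloch's higher Chow group with \emph{rational} coefficients, and $\Ch^j(X)=\Ch^j(X,0)$. The groups of a stack agree with those of its coarse moduli space.

\begin{conj}[see \cite{Gei98,Kah03}]\label{conj}
Let $X$ be smooth and proper over $k$.
\begin{enumerate}
\item \textup{(Parshin)} $\Ch^j(X,i)=0$ for all $j$ and all $i>0$.
\item \textup{(Beilinson)} A class in $\Ch^j(X)$ which is numerically trivial is zero.
\end{enumerate}
\end{conj}

For a variety, part (1) says that $K_i(X)$ is torsion for $i>0$. For a stack, it says the same about the $K$-theory of coherent sheaves on the coarse space.

\subsection{Main results}

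\subsubsection{Cycles on $\Mb_{1,n}$}

\begin{thm}\label{thm: main}
Let $n\geq 1$, let $X=\Mb_{1,n}\times_{\F_p}k$, and let $\ell\neq p$ be a prime.
\begin{enumerate}
\item We have $\Ch^j(X,i)=0$ for all $j$ and all $i>0$.
\item The cycle class map $\Ch^j(X)\otimes_\Q\Q_\ell\to H^{2j}(X_{\ol k},\Q_\ell(j))$ is an isomorphism for all $j$.
\item The ring $\Ch^*(X)$ is spanned by the classes of the closures of the strata indexed by stable graphs. In particular, it is tautological.
\end{enumerate}
Hence Conjecture \ref{conj} holds for $X$.
\end{thm}

This has a consequence for cycles over a global function field.

\begin{cor}\label{cor: global}
Let $E$ be an elliptic curve over $k(t)$ with $j$-invariant $t$, and let $m\geq 1$. Every class in $\Ch^*(E^m)$ which is invariant under $-1$ is a polynomial in the divisors $\{y_i=0\}$ and $\{y_i=y_{i'}\}$. In particular, $\Ch_0(E^m/\pm1)=\Q$.
\end{cor}

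\subsubsection{An equation for Frobenius}

We call a non-zero polynomial in $\Q[T]$ \emph{of odd weight} if all its complex roots have absolute value in $p^{\frac12+\Z}$. Theorem \ref{thm: main} follows by Soul\'e's argument from the next statement.

\begin{thm}\label{thm: frobenius}
In Voevodsky's category of rational motives over $\F_p$, there is a decomposition
\[
M(\Mb_{1,n})\cong\bigoplus_a\Q(a)[2a]^{\oplus r_a}\oplus M'
\]
such that the Frobenius endomorphism of $M'$ is killed by a polynomial of odd weight.
\end{thm}

\subsubsection{Graphs of isogenies}\label{sss: isogenies}

The equation comes from rational equivalences between special cycles. Let $\cM=\cM_{1,1}$ over $\F_p$, let $\cE\to\cM$ be the universal elliptic curve, and let $\cE^m$ be its $m$-fold fibered power. It contains $\cM_{1,m+1}$ as the open substack where the $m$ points are distinct and non-zero. Let $\iota_i$ be the involution $-1$ on the $i^{\mathrm{th}}$ factor of $\cE^m$, and put
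\[
\ep=\prod_{i=1}^m\frac{1-\iota_i}{2}.
\]
For $e\geq1$, let $\cH_e$ be the moduli stack of isogenies $f\co C\to E$ of degree $e$ between elliptic curves. It is finite over $\cM\times\cM$ and of pure dimension one (Lemma \ref{lem: hom}), and it need not be reduced. The stack of tuples $(f,c_1,\ldots,c_m)$ with $c_i\in C$ maps finitely to $\cE^m\times\cE^m$ by
\[
(f,c_1,\ldots,c_m)\mapsto\big((C,c_1,\ldots,c_m),(E,f(c_1),\ldots,f(c_m))\big).
\]
We let $Z_e$ be the direct image of its fundamental cycle.

\begin{thm}\label{thm: modularity}
Let $m\geq2$ be even, and let $\ep$ act through the second factor of $\cM_{1,m+1}\times\cE^m$. For every linear form $\phi\co\Ch^{m+1}(\cM_{1,m+1}\times\cE^m)\to\Q$, the series
\[
\sum_{e\geq1}\phi(\ep Z_e)\,q^e
\]
is the Fourier expansion of a cusp form of weight $m+2$ for $\SL_2(\Z)$.
\end{thm}

In cohomology and in characteristic zero, this is a form of Eichler--Shimura theory. Modulo rational equivalence, the closest earlier work is that of Du \cite{Du}, who proves the modularity of Heegner cycles in the Chow groups of Kuga--Sato varieties over $\ol\Q$. His proof passes through a recurrence for graphs of isogenies, obtained on a family of Kummer surfaces and valid modulo classes supported over finitely many pairs of base points. He also uses the two Frobenius branches of the isogeny correspondence at good primes to exclude vertical classes. Theorem \ref{thm: modularity} should be regarded as a counterpart of Du's recurrence in characteristic $p$, without the error terms. Our proof is independent of his.

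\begin{remark}
The argument is confined to level one. We prove nothing about Kuga--Sato varieties of higher level, and we do not prove that $M'$ is finite-dimensional in the sense of Kimura.
\end{remark}

\subsection{Some remarks on the method}

Embed $E$ in $\PP^2$ as a cubic $W=0$. A map $C\to E$ is then a solution of $W(x)=0$, where $x$ is a triple of sections of a line bundle on $C$. We allow the three sections to have common zeros, and so obtain the space of \emph{quasimaps} \cite{Giv96,CFKM14}. In large degree this space is the zero locus of a section of a vector bundle on a projective bundle. B\'ezout's theorem computes its virtual class, and the answer is visibly killed by $\ep$.

On the other hand, each connected component of the zero locus consists of maps of a fixed degree decorated with base points. Its contribution is a multiple of $Z_e$, and the multiples are governed by the hypergeometric series which uniformizes the modular curve $X_0(3)$. This phenomenon is the quasimap wall-crossing of Ciocan-Fontanine and Kim \cite{CFK20}, which generalizes Givental's mirror theorem \cite{Giv96}. We need a version for families in characteristic $p$, with incidence conditions at points that may be base points, so we give a direct proof. It reduces the wall-crossing to two relations between divisors on a jet scheme of the cone over $E$.

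The spaces of quasimaps are non-reduced and have excess dimension, so these relations cannot be pulled back to them naively. We use the technique of Feng--Yun--Zhang \cite[\S\S5--7]{FYZ}, in which special cycles are realized as derived mapping stacks and their classes are compared through derived Cartesian squares, using the intersection theory of Khan \cite{Kha19}.

\subsection{Notation}

\subsubsection{}
All stacks are over $\F_p$ unless stated otherwise, and $p=2,3$ are allowed. Script letters denote derived stacks, and their fibered products are derived. We identify a line bundle with its first Chern class.

\subsubsection{}
We write $[0]$ for the zero section of $\cE$. The linear system $|3[0]|$ embeds $\cE$ in the bundle $\PP(\cV)$ of lines in a rank three vector bundle $\cV$ on $\cM$, as the zero locus of a cubic form $W$. The form $W$ takes values in a line bundle on $\cM$. Since $\Pic(\cM)$ is torsion this line bundle plays no role, and we write $L^3$ for the twist of $L^{\otimes3}$ by it. For a point $y$ of $\cE$, we let $\ell_y\subset\cV$ be the corresponding line.

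\part{Modularity of the graphs of isogenies}

\section{Derived quasimaps to a plane cubic}

In this section we define the spaces of quasimaps, with and without incidence conditions, and prove the vanishing that comes from B\'ezout's theorem.

\subsection{Virtual classes}\label{ss: VFC}

We use the Chow groups of derived Artin stacks defined in \cite{Kha19}; see also the summary in \cite[\S6.1]{FYZ}. They depend only on the classical truncation, and they satisfy localization and homotopy invariance. A morphism is \emph{quasi-smooth} if it is locally of finite presentation and the fibers of its tangent complex lie in degrees $\leq1$. Every morphism between smooth stacks is quasi-smooth. We need the following facts from \cite[\S3]{Kha19}.
\begin{itemize}
\item A quasi-smooth morphism $f$ has a Gysin map $f^!$, compatible with composition and with Chern classes. In particular a quasi-smooth stack $\sX$ has a virtual class $[\sX]$, and $f^!$ preserves virtual classes.
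\item In a derived Cartesian square, Gysin maps commute with proper pushforward.
\item The virtual class of the derived zero locus of a section of a vector bundle on a smooth stack is the localized top Chern class.
\item A quasi-smooth stack whose dimension equals its virtual dimension is classical, and its virtual class is its fundamental cycle.
\end{itemize}

\subsection{Quasimaps}\label{ss: quasimaps}

Let $\cY=[\{W=0\}/\G_m]$ be the quotient of the affine cone in $\cV$ by scaling. It is a stack over $\cM$ which contains $\cE$ as an open substack.

Let $S$ be a smooth Deligne--Mumford stack of finite type, equipped with an elliptic curve $E\to S$ and a family $C\to S$ of smooth projective geometrically connected curves of genus $g$. We regard $S$ as a stack over $\cM$ by means of $E$.

\begin{defn}
The derived mapping stack $\Map_S(C,\cY_S)$ classifies a line bundle $L$ on $C$, a section $x$ of $L\otimes\cV$, and a trivialization of $W(x)\in R\Gamma(C,L^3)$. We let $\sQ_d$ be the open substack where $L$ has degree $d$ and $x$ does not vanish identically on any fiber of $C$.
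\end{defn}

The classical truncation of $\sQ_d$ is closed in a Quot scheme of $\cV\otimes\cO_C$, so the projection $\pi\co\sQ_d\to S$ is proper. It is empty for $d<0$. At a geometric point $(L,x)$, the section $x$ defines a rational map from $C$ to $E$, which extends to a morphism $f_x\co C\to E$. We call the zeros of $x$ its \emph{base points}. There are $d-3\deg f_x$ of them, counted with multiplicity.

\begin{lemma}\label{lem: qs}
Let $B\subset C$ be a relative effective divisor, possibly empty. The restriction map $\sQ_d\to\Map_S(B,\cY_S)$ is quasi-smooth. In particular $\sQ_d$ is quasi-smooth, of virtual dimension $1-g$ over $S$.
\end{lemma}

\begin{proof}
The relative tangent complex at $(L,x)$ is $R\Gamma(C,K(-B))$, where
\[
K=\big[\,\cO_C\xrightarrow{x}L\otimes\cV\xrightarrow{dW(x)}L^3\,\big]
\]
is placed in degrees $-1,0,1$. Since $E$ is smooth, $dW(x)$ is surjective away from the base points. Its cokernel is therefore a torsion sheaf, and $H^2(C,K(-B))=0$. Riemann--Roch gives $\chi(C,K)=1-g$.
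\end{proof}

For a section $c$ of $C\to S$, we write $h_c$ for the class of $L|_c$ on $\sQ_d$, and $\psi_c$ for the class of the cotangent line at $c$.

\subsection{Incidence conditions}\label{ss: incidence}

Let $c_1,\ldots,c_m$ be disjoint sections of $C$ and let $y_1,\ldots,y_m\in E(S)$. The line $\ell_{y_i}$ lies in the cone, so $[\ell_{y_i}/\G_m]$ is a closed substack of $\cY_S$. It is smooth over $S$.

\begin{defn}
For $0\leq i\leq m$, let $\sQ_d^{(i)}$ be the derived preimage of $\prod_{j\leq i}[\ell_{y_j}/\G_m]$ under the map $\sQ_d\to\cY_S^{\,i}$ given by restriction to $c_1,\ldots,c_i$. Here the products are over $S$.
\end{defn}

Thus $\sQ^{(m)}_d$ is the locus where, for each $i$, either $f_x(c_i)=y_i$ or $c_i$ is a base point. It is quasi-smooth by Lemma \ref{lem: qs}.

We say that the points $y_i$ are \emph{free} if $S=S_0\times_\cM\cE^m$, the $y_i$ are the projections to $\cE$, and $C$ and all its sections under consideration are pulled back from $S_0$. In this case the involutions $\iota_i$ act on $S$, and $\ep$ acts on $\Ch^*(S)$.

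\begin{prop}\label{prop: bezout}
Suppose that $m\geq1$, that the $y_i$ are free, and that $d>m+2g-2$. Then for any section $c_0$ of $C$ over $S_0$ we have
\[
\ep\,\pi_*[\sQ^{(m)}_d]=0,\qquad \ep\,\pi_*\big(h_{c_0}\cap[\sQ_d^{(m)}]\big)=0.
\]
\end{prop}

\begin{proof}
Put $\Sigma=c_1+\cdots+c_m$. For a line bundle $L$ of degree $d$, let
\[
\cF_L=\ker\Big(L\otimes\cV\to\bigoplus_i L|_{c_i}\otimes\cV/\ell_{y_i}\Big).
\]
The form $W$ carries $\cF_L$ into $L^3(-\Sigma)$. By its definition as a fibered product, $\sQ_d^{(m)}$ classifies $L$, a non-zero $x\in R\Gamma(C,\cF_L)$, and a trivialization of $W(x)\in R\Gamma(C,L^3(-\Sigma))$.

The bundle $\cF_L$ contains $L(-\Sigma)\otimes\cV$ with torsion quotient. So the hypothesis on $d$ implies that $\cF_L$ and $L^3(-\Sigma)$ have no $H^1$. Choose a Poincar\'e bundle on $C\times\Pic^d$ over $S_0$, and let $\cG$ and $\cW$ be the vector bundles on $\Pic^d_{C/S}$ with fibers $H^0(\cF_L)$ and $H^0(L^3(-\Sigma))$. Then $\sQ^{(m)}_d$ is the derived zero locus of a section of $\cW\otimes\cO(3)$ on $\PP(\cG)$, and $h_{c_0}$ is the sum of $c_1(\cO(1))$ and a class defined over $S_0$.

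By the projective bundle formula, the images of $[\sQ^{(m)}_d]$ and $h_{c_0}\cap[\sQ^{(m)}_d]$ in $\Ch^*(\Pic^d_{C/S})$ are polynomials in the Chern classes of $\cG$ and in classes defined over $S_0$. The $K$-theory class of $\cG$ depends on $y_i$ only through the line bundle $\ell_{y_i}\cong y_i^*\cO(-3[0])$, which is invariant under $\iota_i$. Hence both images are invariant under each $\iota_i$, and so are their direct images on $S$.
\end{proof}

\section{Jets on the cone}

In this section we study a quasimap near a single point of $C$. Fix integers $r\geq1$ and $N>3r$. The results will be applied to $\sQ_d$ for $d\leq r$.

\subsection{Stratification by order of vanishing}

Let $\cB$ be the classifying stack of the group of automorphisms $t\mapsto a_1t+\cdots+a_{N-1}t^{N-1}$ of $\F_p[t]/t^N$. It carries a universal thickened point $D$ of length $N$, and $\Ch^1(\cB)$ is spanned by the class $\psi$ of the cotangent line.

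\begin{defn}
For $0\leq b\leq r$, consider the smooth stack over $\cM\times\cB$ which classifies a line bundle $L$ on $D$ and a section $x\in t^b(L\otimes\cV)$ whose order of vanishing $\ord(x)$ is at most $r$. We let $\sU^{\geq b}$ be the derived zero locus of $W(x)$, regarded as a section of the rank $N-3b$ vector bundle $t^{3b}L^3$.
\end{defn}

The stack $\sU:=\sU^{\geq0}$ is open in $\Map(D,\cY)$. We let $h$ be the class on $\sU$ of the fiber of $L$ at $t=0$. The virtual dimension of $\sU^{\geq b}$ over $\cM\times\cB$ is
\[
3(N-b)-N-(N-3b)=N,
\]
which is independent of $b$. Put $n_0=N+\dim(\cM\times\cB)$, and let $u_b\in\Ch_{n_0}(\sU)$ be the image of $[\sU^{\geq b}]$ under the natural closed immersion $\sU^{\geq b}\to\sU$.

Let $U_b\subset\sU^{\geq b}$ be the open substack where $\ord(x)=b$. The $U_b$ stratify $\sU$. Taking the line spanned by the leading coefficient of $x$ defines a morphism $\ev\co U_b\to\cE$.

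\begin{lemma}\label{lem: strata}
The stack $U_b$ is smooth of dimension $n_0$. The group $\Ch^1(U_b)$ is spanned by $\ev^*[0]$ and $\psi$. Writing $y$ for the second coordinate of $U_b\times_\cM\cE$, the group $\Ch^1(U_b\times_\cM\cE)$ is spanned by these two classes together with $\{y=0\}$ and $\{y=\ev\}$.
\end{lemma}

\begin{proof}
Trivialize $L$ and write $x=t^b(v_0+v_1t+\cdots)$. The equations say that $v_0$ is a non-zero point of the cone, and that each $v_i$ with $0<i<N-3b$ satisfies one affine-linear equation with linear part $dW(v_0)\neq0$. The other $v_i$ are arbitrary. So the section is transverse, and its zero locus is an iterated affine bundle over the punctured cone. The automorphism group of $L$ is the product of $\G_m$ and a split unipotent group. By homotopy invariance, pullback therefore identifies $\Ch^1(U_b)$ with $\Ch^1(\cE\times\cB)$, and $\Ch^1(U_b\times_\cM\cE)$ with $\Ch^1(\cE^2\times\cB)$.

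Since $\Ch^1(\cM)=0$, the group $\Ch^1(\cE^i)$ injects into the $(-1)$-invariant part of $\Pic(E^i)_\Q$, where $E$ is the geometric generic fiber of $\cE$. This part is the rational N\'eron--Severi group of $E^i$. As $E$ has no complex multiplication, it is spanned by the origin if $i=1$, and by the two axes and the diagonal if $i=2$.
\end{proof}

\begin{remark}
The cone over a plane cubic is log canonical, and the equality of the dimensions of the $U_b$ reflects the equidimensionality of the jet schemes of such singularities \cite{EM04}.
\end{remark}

\subsection{The leading coefficient}

The next lemma is where we use that an elliptic curve contains no rational curve.

\begin{lemma}\label{lem: closed}
The union $\Gamma\subset\sU\times_\cM\cE$ of the graphs of the maps $\ev\co U_b\to\cE$ is closed.
\end{lemma}

\begin{proof}
Since $\Gamma$ is constructible, it suffices to show that it is stable under specialization. Let $R$ be a discrete valuation ring with a smooth cubic form $W$ over it, and let $x=\sum_{i<N}x_it^i\in R[t]^3$ satisfy $W(x)\equiv0\pmod{t^N}$. Suppose that $x$ has order $b'$ at the generic point and order $b\leq r$ at the closed point. For $x_i\neq0$, let $\ol{[x_i]}$ denote the specialization of the point $[x_i]\in\PP^2$. We must show that $\ol{[x_{b'}]}=\ol{[x_b]}$.

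Let $\val(x_i)$ be the least valuation of a coordinate of $x_i$, and consider the lower convex hull of the points $(i,\val(x_i))$ for $b'\leq i\leq b$. Its slopes are negative, because $\val(x_b)=0<\val(x_i)$ for $i<b$. Take an edge of slope $-s$, with endpoints lying over $i_1<i_2$. After extending $R$, choose $\alpha\in R$ of valuation $s$. Divide $x(\alpha t)$ by a coefficient of least valuation and reduce it modulo the maximal ideal. The result is a vector of polynomials
\[
w=w_{i_1}t^{i_1}+\cdots+w_{i_2}t^{i_2},\qquad [w_{i_1}]=\ol{[x_{i_1}]},\quad [w_{i_2}]=\ol{[x_{i_2}]}.
\]
The terms with $i>b$ disappear since $\val(x_i)+is>bs$. Now $W(w)$ is divisible by $t^N$ and has degree at most $3r<N$, so it vanishes. Hence $w$ defines a map from $\PP^1$ to a smooth cubic, which must be constant. Its values at $0$ and $\infty$ are $[w_{i_1}]$ and $[w_{i_2}]$. Applying this to the successive edges gives the claim.
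\end{proof}

The projection of $\Gamma$ to the classical truncation of $\sU$ is proper, and it is bijective on points with values in any field. It is therefore a finite universal homeomorphism. In characteristic $p$ such a morphism induces isomorphisms on perfections and on rational Picard groups, also after base change. So the maps $\ev$ glue to a morphism from the perfection of $\sU$ to $\cE$, and we obtain rational divisor classes
\[
H=\ev^*[0]\ \text{ on }\sU,\qquad \Delta=(\ev\times\mathrm{Id})^*[\text{diagonal}]\ \text{ on }\sU\times_\cM\cE .
\]

\subsection{Two relations between divisors}

Let $\wt\cY\subset\cY\times_\cM\cE$ be the closed substack with fiber $[\ell_y/\G_m]$ over $y\in\cE$. It is smooth, of the same dimension as $\cY$. Restriction to $t=0$ is a quasi-smooth map $\sU\to\cY$, because $D$ is affine and $\cY$ is quasi-smooth. Hence $\wt\sU:=\sU\times_\cY\wt\cY$ is quasi-smooth of virtual dimension $n_0$. Let $\wt u\in\Ch_{n_0}(\sU\times_\cM\cE)$ be the image of its virtual class. We also write $u_b$ for the pullback of $u_b$ to $\sU\times_\cM\cE$.

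\begin{prop}\label{prop: local}
For $0\leq b\leq r$ there are rational numbers $\mu_b,\nu_b,\lambda_b$, and rational linear combinations $\xi_b$ of $H$, $\psi$ and $\{y=0\}$, such that $\mu_0=\lambda_0=1$, $\nu_0=0$, and
\begin{align}
h\cap u_0&=\sum_b(3\mu_bH+\nu_b\psi)\cap u_b&&\text{in }\Ch_{n_0-1}(\sU),\label{eq: local h}\\
\wt u&=\sum_b(\lambda_b\Delta+\xi_b)\cap u_b&&\text{in }\Ch_{n_0}(\sU\times_\cM\cE).\label{eq: local inc}
\end{align}
\end{prop}

\begin{proof}
The class $[\sU^{\geq b}]$ restricts to the fundamental class of $U_b$. By Lemma \ref{lem: strata} and the localization sequence, every element of $\Ch_{n_0-1}(\sU^{\geq b})$ is thus a linear combination of $H\cap[\sU^{\geq b}]$, $\psi\cap[\sU^{\geq b}]$ and a class supported where $\ord(x)>b$. On $U_0$ we have $h=3H$. This gives \eqref{eq: local h} by induction on $b$. The proof of \eqref{eq: local inc} is the same, starting from the fact that $\wt\sU$ is the graph of $\ev$ over $U_0$.
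\end{proof}

We fix such a choice of coefficients and put
\[
\mu=\sum_b\mu_bz^b,\quad\nu=\sum_b\nu_bz^b,\quad\lambda=\sum_b\lambda_bz^b,\quad\xi=\sum_b\xi_bz^b.
\]

\section{The contribution of the base points}

We now pull Proposition \ref{prop: local} back to the spaces of quasimaps, determine the unknown coefficients by taking $C=\PP^1$, and prove Theorem \ref{thm: modularity}. Until \S\ref{ss: proof modularity}, all degrees $d$ are at most $r$ and all series are taken modulo $z^{r+1}$.

\subsection{Evaluation classes}

Let $S$, $C$ and $E$ be as in \S\ref{ss: quasimaps}, and let $c$ be a section of $C$. A non-zero section of $L\otimes\cV$ vanishes to order at most $d$ at $c$. Restriction to the divisor $Nc$ therefore defines a morphism $\rho_c\co\sQ_d\to\sU$. For $y\in E(S)$ we put
\[
H_c=\rho_c^*H,\qquad\Delta_{c,y}=(\rho_c,y)^*\Delta.
\]
An \emph{evaluation class} is a polynomial in such classes and in classes pulled back from $S$. It makes sense on all the $\sQ_d$ at once, and for an evaluation class $\gamma$ we define
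\[
\langle\gamma\rangle=\sum_dz^d\,\pi_*\big(\gamma\cap[\sQ_d]\big)\in\Ch^*(S)[z]/z^{r+1}.
\]
We extend this bracket $\Q[z]$-linearly.

Adding a base point of multiplicity $b$ at $c$ defines a closed immersion
\[
s_{bc}\co\sQ_{d-b}\to\sQ_d,\qquad(L,x)\mapsto(L(bc),x),
\]
which does not change $f_x$. For any section $c'$, the morphism $\ev\circ\rho_{c'}$ on the perfection of $\sQ_d$ is determined by its values $f_x(c')$ at geometric points. It follows that \emph{evaluation classes are compatible with pullback by $s_{bc}$}, whether or not $c$ meets the sections that define them.

\subsection{Base points at the markings}

Let $c_i$ and $y_i$ be as in \S\ref{ss: incidence}. Write $\Delta_i=\Delta_{c_i,y_i}$, and let $\xi^{(i)}$ be the pullback of $\xi$ by $(\rho_{c_i},y_i)$.

\begin{lemma}\label{lem: pullback}
If $c$ is disjoint from $c_1,\ldots,c_i$, then in $\Ch_*(\sQ^{(i)}_d)$ we have
\begin{equation}\label{eq: global h}
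h_c\cap[\sQ_d^{(i)}]=\sum_b(3\mu_bH_c+\nu_b\psi_c)\cap(s_{bc})_*[\sQ^{(i)}_{d-b}].
\end{equation}
If $i<m$ and $c=c_{i+1}$, then in the same group we have
\begin{equation}\label{eq: global inc}
[\sQ_d^{(i+1)}]=\sum_b\big(\lambda_b\Delta_{i+1}+\xi^{(i+1)}_b\big)\cap(s_{bc})_*[\sQ^{(i)}_{d-b}].
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem: qs} with $B=Nc+c_1+\cdots+c_i$. Since the $[\ell_{y_j}/\G_m]$ are smooth over $S$, it shows that $\sQ^{(i)}_d\to\sU\times_{\cM\times\cB}S$ is quasi-smooth. As $S$ is smooth, the maps
\[
\rho_c\co\sQ^{(i)}_d\to\sU,\qquad(\rho_c,y)\co\sQ_d^{(i)}\to\sU\times_\cM\cE
\]
are then quasi-smooth, for any $y\in E(S)$. We claim that the square
\[
\begin{tikzcd}
\sQ^{(i)}_{d-b}\ar[r,"s_{bc}"]\ar[d]&\sQ^{(i)}_d\ar[d,"\rho_c"]\\
\sU^{\geq b}\ar[r]&\sU
\end{tikzcd}
\]
is derived Cartesian. The incidence conditions are imposed away from $c$, so we may assume $i=0$. Each corner is then a derived zero locus of $W$, and it suffices to check the claim separately on the source and on the target of $W$. There it is the pair of identities
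\begin{align*}
R\Gamma(L(-bc)\otimes\cV)&=R\Gamma(L\otimes\cV)\times_{(L\otimes\cV)|_{Nc}}t^b(L\otimes\cV)|_{Nc},\\
R\Gamma(L^3(-3bc))&=R\Gamma(L^3)\times_{L^3|_{Nc}}t^{3b}L^3|_{Nc}.
\end{align*}
By base change we obtain $\rho_c^!u_b=(s_{bc})_*[\sQ^{(i)}_{d-b}]$, and \eqref{eq: global h} is the Gysin pullback of \eqref{eq: local h}. For $c=c_{i+1}$, the derived preimage of $\wt\sU$ under $(\rho_c,y_{i+1})$ is $\sQ_d^{(i+1)}$ by definition. So \eqref{eq: global inc} is the Gysin pullback of \eqref{eq: local inc}.
\end{proof}

\begin{prop}\label{prop: markings}
Suppose that the $y_i$ are free, and let $c_0$ be a section disjoint from $c_1,\ldots,c_m$. Then
\begin{align}
\ep\sum_dz^d\,\pi_*[\sQ_d^{(m)}]&=\lambda^m\,\ep\,\langle\Delta_1\cdots\Delta_m\rangle,\label{eq: mark 1}\\
\ep\sum_dz^d\,\pi_*\big(h_{c_0}\cap[\sQ_d^{(m)}]\big)&=\lambda^m\,\ep\,\big\langle(3\mu H_{c_0}+\nu\psi_{c_0})\,\Delta_1\cdots\Delta_m\big\rangle.\label{eq: mark 2}
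\end{align}
\end{prop}

\begin{proof}
For \eqref{eq: mark 2}, first apply \eqref{eq: global h} with $i=m$ and $c=c_0$. In both cases, then apply \eqref{eq: global inc} for $i=m-1,\ldots,0$. Evaluation classes commute with the maps $(s_{bc})_*$. So before applying $\ep$, we get the two formulas with $\prod_i(\lambda\Delta_i+\xi^{(i)})$ in place of $\lambda^m\Delta_1\cdots\Delta_m$.

The stack $\sQ_d$ is pulled back from $S_0$, so $\iota_i$ acts on it and preserves its virtual class. It also fixes $\xi^{(i)}$ and the factors with index different from $i$. Hence every term of the product which involves some $\xi^{(i)}$ is killed by $\ep$.
\end{proof}

\subsection{Moving base points}

Consider the base change from $S$ to $S'=C$, over which the curve acquires a tautological section $c$. The class $H_c$ on $\sQ_d\times_SC$ has degree $\deg f_x$ on the fiber over $(L,x)$. So $\deg f_x$ is locally constant, and there is an open-closed decomposition
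\[
\sQ_d=\coprod_{0\leq 3e\leq d}\sQ_{d,e}
\]
according to its value $e$. Let $\langle\gamma\rangle=\sum_e\langle\gamma\rangle_e$ be the corresponding decomposition of the bracket. The component $\sQ_{3e,e}$ is the locus without base points, so it is the derived stack $\Map_e(C,E)$ of maps of degree $e$.

\begin{prop}\label{prop: ODE}
For any evaluation class $\gamma$, we have
\[
z\frac{d}{dz}\langle\gamma\rangle_e=\big(3e\mu+(2g-2)\nu\big)\langle\gamma\rangle_e.
\]
\end{prop}

\begin{proof}
Apply \eqref{eq: global h} over $S'$, with $i=0$ and the tautological section $c$. Restrict it to $\sQ_{d,e}\times_SC$, cap with $\gamma$, and push forward to $S$. The maps $s_{bc}$ preserve $e$, $\gamma$ and $H_c$. The degrees of $h_c$, $H_c$ and $\psi_c$ along $C$ are $d$, $e$ and $2g-2$ respectively. Writing $\langle\gamma\rangle_e=\sum_dG_dz^d$, we obtain
\[
d\,G_d=\sum_b\big(3e\mu_b+(2g-2)\nu_b\big)G_{d-b}.\qedhere
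\]
\end{proof}

\subsection{Calculation of the coefficients}

Put
\[
I=\sum_{b\geq0}a_bz^b,\qquad a_b=\frac{(3b)!}{(b!)^3}.
\]

\begin{prop}\label{prop: constants}
We have $\mu=(1-27z)^{-1}I^{-2}$ and $\lambda^2=I^{-2}$.
\end{prop}

\begin{proof}
Take $S=\Spec\F_p$, any elliptic curve $E$, and $C=\PP^1$. Then $\sQ_d$ is the derived intersection of $3d+1$ cubics in $\PP^{3d+2}$. Every $f_x$ is constant, so its value defines a morphism from the perfection of $\sQ_d$ to $E$. The image of the one-cycle $[\sQ_d]$ under this morphism is $g_d[E]$, where $g_d=\deg(H_c\cap[\sQ_d])$ for any point $c$. Put $G=\sum g_dz^d$.

We first show that $G=I^2$, by the torus localization of \cite{Giv96}. The group $\G_m$ acts on $\PP^1$, hence on $\sQ_d$, and the morphism to $E$ is invariant. So $H_c$ has an equivariant lift pulled back from $E$. The fixed components of $\PP^{3d+2}$ are the planes $P_b=\{v\,t_0^{d-b}t_1^b\}$ for $0\leq b\leq d$, and $\sQ_d$ meets $P_b$ in a copy of $E$. Let $\eta$ be the hyperplane class of $P_b$ and let $\hbar$ be the equivariant parameter. The normal bundle of $P_b$ has Chern roots $\eta+(i-b)\hbar$ for $0\leq i\leq d$ and $i\neq b$, each three times. The bundle of equations has Chern roots $3\eta+(i-3b)\hbar$ for $0\leq i\leq3d$, and its fixed part cuts out $E$. The localization formula for zero loci (\cite[\S1]{GP99}, which holds over any field by \cite{EG98}) gives
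\[
g_d=\sum_{b=0}^d\int_E[0]\cdot\frac{\prod_{i\neq3b}(3\eta+(i-3b)\hbar)}{\prod_{i\neq b}(\eta+(i-b)\hbar)^3}=\sum_{b=0}^da_ba_{d-b}.
\]

By B\'ezout's theorem, $h_c\cap[\sQ_d]$ has degree $3^{3d+1}$. Since $\psi_c=0$ here, \eqref{eq: global h} gives $3\mu G=3/(1-27z)$. This proves the formula for $\mu$.

Finally take $S=E\times E$ and $m=2$, with $c_1=0$, $c_2=\infty$ and free points $y_1,y_2$. Let $\delta$ be the class of the diagonal of $S$. Then $\langle\Delta_1\Delta_2\rangle=G\delta$. By Proposition \ref{prop: bezout}, only $d=0$ contributes to the left side of \eqref{eq: mark 1}, and its contribution is $\ep\delta$. Thus $\ep\delta=\lambda^2G\,\ep\delta$. The class $\ep\delta$ is half the difference of the diagonal and the anti-diagonal, so it is non-zero. Hence $\lambda^2G=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: modularity}}\label{ss: proof modularity}

\subsubsection{Modular forms of level three}

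Let $q=e^{2\pi i\tau}$, and put
\[
\vartheta=\sum_{a,b\in\Z}q^{a^2+ab+b^2},\qquad z=\frac{\eta(3\tau)^{12}}{\eta(\tau)^{12}+27\eta(3\tau)^{12}}=q-15q^2+\cdots,
\]
where $\eta$ now denotes the Dedekind eta function. We use the following classical facts \cite{BB91,BBG95}. The function $z$ is a Hauptmodul for $\Gamma_0(3)$, the square $\vartheta^2$ is a holomorphic modular form of weight two for $\Gamma_0(3)$, and
\begin{equation}\label{eq: borwein}
I(z)=\vartheta,\qquad q\frac{dz}{dq}=z(1-27z)\vartheta^2.
\end{equation}
We identify $\Q[[z]]$ with $\Q[[q]]$ by this change of variable. By \eqref{eq: borwein} and Proposition \ref{prop: constants},
\begin{equation}\label{eq: mirror}
z\frac{d}{dz}\log q\equiv\mu\pmod{z^{r+1}}.
\end{equation}

\subsubsection{The terms without base points}

Take $S_0=\cM_{1,m+1}\times\cM$, so that $S=\cM_{1,m+1}\times\cE^m$. Let $(C,c_0,\ldots,c_m)$ be the universal curve over the first factor, with origin $c_0$.

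\begin{lemma}\label{lem: hom}
For $e\geq1$, the stack $\cH_e$ has pure dimension one, and
\[
\pi_*\big(H_{c_0}\Delta_1\cdots\Delta_m\cap[\Map_e(C,E)]\big)=Z_e|_S.
\]
For $e=0$, the left side is killed by $\ep$.
\end{lemma}

\begin{proof}
Over $\cM\times\cM$, the derived locus $\{f(c_0)=0\}$ in $\Map_e(C,E)$ is quasi-smooth of virtual dimension one. For $e\geq1$ its classical truncation is $\cH_e$. An elliptic curve over an algebraically closed field has finitely many subgroup schemes of order $e$, so $\dim\cH_e\leq1$. Hence this locus is classical of pure dimension one, and its virtual class is the fundamental cycle of $\cH_e$. The divisors $\Delta_i$ then cut out the graph $y_i=f(c_i)$ transversally.

For $e=0$ the map $f$ is constant, so $H_{c_0}\Delta_i=H_{c_0}\cdot\{y_i=0\}$. This is invariant under $\iota_i$.
\end{proof}

\subsubsection{Conclusion of the proof}

Let $\gamma=H_{c_0}\Delta_1\cdots\Delta_m$. The series $\langle\gamma\rangle_e$ is divisible by $z^{3e}$, and the differential equation of Proposition \ref{prop: ODE} determines it from its coefficient of $z^{3e}$. Since $g=1$, the series $q^{3e}$ satisfies the same equation by \eqref{eq: mirror}. So Lemma \ref{lem: hom} gives
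\[
\ep\langle\gamma\rangle\equiv\sum_{e\geq1}q^{3e}\,\ep Z_e\pmod{z^{r+1}}.
\]
By Proposition \ref{prop: bezout}, the series
\[
P(z)=\frac13\sum_{d\geq0}z^d\,\ep\,\pi_*\big(h_{c_0}\cap[\sQ^{(m)}_d]\big)
\]
is a polynomial of degree at most $m$. It does not depend on $r$. The class $\psi_{c_0}$ is pulled back from $\cM$, so it vanishes. Substituting Proposition \ref{prop: constants} into \eqref{eq: mark 2}, and using that $m$ is even, we find
\begin{equation}\label{eq: key}
\sum_{e\geq1}q^{3e}\,\ep Z_e=\vartheta^{m+2}(1-27z)P(z)
\end{equation}
modulo $z^{r+1}$. As $r$ is arbitrary, \eqref{eq: key} holds exactly.

Apply $\phi$ to \eqref{eq: key}. The right side becomes the expansion of a meromorphic modular form $R(\tau)$ of weight $m+2$ for $\Gamma_0(3)$. Its poles in the upper half plane are among those of $z$, so they lie in a single orbit. The function $f(\tau)=R(\tau/3)$ has weight $m+2$ for $\Gamma^0(3)$, and its poles lie in a single $\Gamma^0(3)$-orbit. Its expansion is $\sum_{e\geq 1}\phi(\ep Z_e)q^e$, so it is also invariant under $\tau\mapsto\tau+1$. This translation and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)\in\Gamma^0(3)$ generate $\SL_2(\Z)$. Hence $f$ has weight $m+2$ for $\SL_2(\Z)$.

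In $\mathrm{PSL}_2(\Z)$ the image of $\Gamma^0(3)$ has index four, and the stabilizers of points have order at most three. So every $\SL_2(\Z)$-orbit in the upper half plane contains at least two $\Gamma^0(3)$-orbits. It follows that $f$ has no poles. Its expansion has no constant term, so it is a cusp form. \qed

\begin{example}
For $m=10$, equation \eqref{eq: key} is $\ep Z_1$ times the classical identity $\eta(3\tau)^{24}=\vartheta^{12}(1-27z)z^3$.
\end{example}

\part{Frobenius and algebraic cycles}

\section{An equation for Frobenius}

The goal of this section is to prove Theorem \ref{thm: frobenius}. Theorem \ref{thm: modularity} holds only on an open stack, so we argue by induction on the number of markings and work modulo the motives which occur on the boundary.

\subsection{Motives over a finite field}

Let $\cD$ be Voevodsky's triangulated category of geometric motives over $\F_p$ with rational coefficients \cite{Voe00,CD19}. The motives $M(X)$ and $M^c(X)$ of a separated Deligne--Mumford stack are those of its coarse space (cf. \cite{Cho12}). We use the localization triangles and the projective bundle formula for $M^c$, the formula $M^c(X/G)=M^c(X)^G$ for a finite group $G$, and the equality $M(X)=M^c(X)$ for proper $X$.

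If $X$ is a smooth stack of pure dimension $d$, its coarse space is \'etale locally a quotient of a smooth variety by a finite group. With rational coefficients it therefore satisfies Poincar\'e duality $M(X)\cong M^c(X)^\vee(d)[2d]$. In particular
\begin{equation}\label{eq: hom}
\Hom(M(X),\Q(j)[2j-i])=\Ch^j(X,i),\qquad\Hom(M(X),M^c(X'))=\Ch_d(X\times X').
\end{equation}

The Frobenius endomorphisms of smooth $\F_p$-schemes commute with finite correspondences and with products. They define a tensor automorphism $F$ of the identity functor of $\cD$, which acts on $\Q(a)$ by $p^a$. Consequently, if $F$ is killed by coprime polynomials on two motives, then there are no non-zero morphisms between them.

By \cite{Qui72}, over a finite field $\Hom(\Q,\Q(a)[b])=0$ unless $a=b=0$. So the finite direct sums of objects $\Q(a)[b]$, which we call \emph{Tate motives}, form a thick subcategory of $\cD$.

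\begin{defn}
A motive is \emph{of odd weight} if its Frobenius is killed by a polynomial of odd weight. We let $\cA\subset\cD$ be the full subcategory of direct sums of a Tate motive and a motive of odd weight.
\end{defn}

\begin{lemma}\label{lem: A}\hfill
\begin{enumerate}
\item The subcategory $\cA$ is thick, and it is stable under duality and under tensor product with Tate motives.
\item Let $M\in\cD$ and let $\Phi$ be a polynomial of odd weight. If the endomorphism $\Phi(F)$ of $M$ vanishes in the Verdier quotient $\cD/\cA$, then $M\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If two polynomials kill $F$ on two terms of an exact triangle, then their product kills it on the third. So the motives of odd weight form a thick subcategory. There are no non-zero morphisms in either direction between this subcategory and the Tate motives, so their direct sum is thick. Duality inverts the roots of the polynomials, and Tate twists multiply them by powers of $p$.

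(2) The morphism $\Phi(F)$ factors through some $A\in\cA$. On $A$, Frobenius is killed by a product $R_0R_1$, where the roots of $R_0$ are integral powers of $p$ and $R_1$ has odd weight. Then $R_0R_1\Phi$ kills $F$ on $M$. Since $\cD$ is idempotent complete, $M=M_0\oplus M_1$, where $R_0(F)$ kills $M_0$ and $(R_1\Phi)(F)$ kills $M_1$. On $M_0$ the map $\Phi(F)$ is invertible, so $M_0$ is a direct summand of $A$.
\end{proof}

\subsection{Isogenies of $p$-power degree}

The cycle $Z_e$ is finite over the first factor of $\cE^m\times\cE^m$. It defines an endomorphism $T_e$ of $M(\cE^m)$ which commutes with the $\iota_i$, and $T_1$ is the identity. The Frobenius of $\cE^m$ is finite and radicial of degree $p^{m+1}$, so its transpose is $V=p^{m+1}F^{-1}$. The next lemma is the Eichler--Shimura congruence relation, and we include a proof in order to fix the multiplicities.

\begin{lemma}\label{lem: ES}
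On $\ep M(\cE^m)$ we have $T_{p^n}=\sum_{a+b=n}F^aV^b$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Every irreducible component of $\cH_{p^n}$ is one-dimensional and quasi-finite over $\cM$, so it meets the ordinary locus. An ordinary elliptic curve over an algebraically closed field has exactly one subgroup scheme isomorphic to $\mu_{p^a}\times\Z/p^b$ for each pair with $a+b=n$, and it has no others of order $p^n$. So the components are indexed by these pairs. Write $\Fr$ and $\Ver$ for the relative Frobenius and the Verschiebung, and put $c=|a-b|$. The reduced component indexed by $(a,b)$ is a copy of $\cM$, which parametrizes
\[
p^b\Fr^c\co C\to C^{(p^c)}\quad\text{if }a\geq b,\qquad\qquad p^a\Ver^c\co E^{(p^c)}\to E\quad\text{if }a<b.
\]
By \cite[Theorem 2.1]{Kat81}, the locus where such an isogeny deforms is given in Serre--Tate coordinates by $q_C^{p^au}=q_E^{p^bv}$, with $u,v\in\Z_p^\times$. Hence the component has multiplicity $p^{\min(a,b)}$.

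Fiberwise multiplication by $p$ on $\cE^m$, which we denote by $[p]$, acts on $\ep M(\cE^m)$ as $p^m$ \cite{DM91}. If $a\geq b$, the reduced component of $Z_{p^n}$ is the graph of $F^c\circ[p]^b$. Its contribution to $T_{p^n}$ is
\[
p^b\cdot p^{bm}F^c=F^aV^b.
\]
If $a<b$, the reduced component is the image of the map $(F^c,[p]^b)\co\cE^m\to\cE^m\times\cE^m$. This map factors through the component by the relative Frobenius $\Fr^c$ on the $m$ points, which has degree $p^{cm}$. So the contribution is
\[
p^a\cdot p^{-cm}\cdot p^{bm}V^c=F^aV^b.\qedhere
\]
\end{proof}

\subsection{The induction}

\begin{prop}\label{prop: induction}
For every $m\geq0$, the motives $M^c(\cE^m)$, $M^c(\cM_{1,m+1})$ and $M(\Mb_{1,m+1})$ lie in $\cA$.
\end{prop}

\begin{proof}
For $m=0$ the coarse spaces are $\mathbf{A}^1$ and $\PP^1$. Let $m\geq1$ and assume the result for smaller values. Abbreviate $U=\cE^m$, $U^\circ=\cM_{1,m+1}$ and $X=\Mb_{1,m+1}$.

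\emph{Step 1: the boundaries.} The complement $U-U^\circ$ is stratified, according to the coincidences among the points and the origin, by copies of $\cM_{1,n}$ with $n\leq m$. Each stratum of $X-U^\circ$ is a finite quotient of a product of spaces $\cM_{0,n'}$ and at most one space $\cM_{1,n}$ with $n\leq m$. The motives $M^c(\cM_{0,n'})$ are Tate. So by Lemma \ref{lem: A}(1), the restriction maps
\[
M^c(U)\to M^c(U^\circ)\leftarrow M^c(X)
\]
are isomorphisms in $\cD/\cA$. By duality the same is true of $M(U)\leftarrow M(U^\circ)\to M(X)$. The canonical map $M(U^\circ)\to M^c(U^\circ)$ factors through $M(X)=M^c(X)$, and also through $M(U)\to M^c(U)$. We conclude that both maps in
\begin{equation}\label{eq: isos}
M(U^\circ)\to M(U)\to M^c(U)
\end{equation}
are isomorphisms in $\cD/\cA$, and that it suffices to prove $M(U)\in\cA$.

\emph{Step 2: reduction to $\ep M(U)$.} The fiberwise quotient of $U$ by $\iota_i$ is a $\PP^1$-bundle over $\cE^{m-1}$, so the $\iota_i$-invariant part of $M(U)$ lies in $\cA$. Hence $(1-\ep)M(U)\in\cA$. The product $\iota_1\cdots\iota_m$ acts trivially on the coarse space of $U$, so $\ep M(U)=0$ if $m$ is odd. From now on we assume that $m$ is even.

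\emph{Step 3: the equation.} Let $S_{m+2}$ be the space of cusp forms of weight $m+2$ for $\SL_2(\Z)$, let $s$ be its dimension, and let $T(p)$ be the Hecke operator on it. Put
\[
D(w)=\det\big(1-T(p)w+p^{m+1}w^2\mid S_{m+2}\big),\qquad\Phi(T)=T^{2s}D(1/T)\in\Q[T].
\]
By Deligne \cite[Th\'eor\`eme 8.2]{Del74}, the roots of $\Phi$ have absolute value $p^{(m+1)/2}$. So $\Phi$ has odd weight.

For a normalized eigenform $\sum a_eq^e$ we have $\sum_na_{p^n}w^n=(1-a_pw+p^{m+1}w^2)^{-1}$. It follows that for every element of $S_{m+2}$, the product $D(w)\sum_na_{p^n}w^n$ has no terms of degree $\geq2s-1$. By Theorem \ref{thm: modularity}, the same holds for the series
\[
D(w)\sum_{n\geq0}(\ep Z_{p^n})\,w^n\in\Ch^{m+1}(U^\circ\times U)[[w]].
\]
Under \eqref{eq: hom}, the class $\ep Z_e$ is the composite
\[
M(U^\circ)\to M(U)\xrightarrow{\ep T_e}M(U)\to M^c(U).
\]
We now compute in the endomorphism ring of $\ep M(U)$ in $\cD/\cA$, where the maps \eqref{eq: isos} may be cancelled. By Lemma \ref{lem: ES}, the series $D(w)(1-Fw)^{-1}(1-Vw)^{-1}$ has no terms of degree $\geq2s-1$. Therefore $D(w)(1-Fw)^{-1}$ has no term of degree $2s$. Its coefficient of $w^{2s}$ is $\Phi(F)$, so $\Phi(F)=0$ in this ring. Lemma \ref{lem: A}(2) gives $\ep M(U)\in\cA$.
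\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: frobenius}]
Let $X=\Mb_{1,n}$. By Proposition \ref{prop: induction}, $M(X)$ is the direct sum of a motive $M'$ of odd weight and finitely many objects $\Q(a)[b]$. By \eqref{eq: hom}, we have $\Hom(M(X),\Q(a)[b])=0$ for $b>2a$. Since $X$ is smooth and proper, duality gives $\Hom(\Q(a)[b],M(X))=0$ for $b<2a$. So only $b=2a$ occurs.
\end{proof}

\section{Chow groups and higher Chow groups}

\subsection{Proof of Theorem \ref{thm: main}}

Higher Chow groups commute with filtered unions of base fields, so we may assume that $k$ is finite. Then
\[
\Ch^j(X,i)=\Hom_\cD\big(M(\Mb_{1,n})\otimes M(\Spec k),\,\Q(j)[2j-i]\big).
\]
Insert the decomposition of Theorem \ref{thm: frobenius}. Frobenius has finite order on $M(\Spec k)$, so $M'\otimes M(\Spec k)$ has odd weight and contributes nothing. We are left with
\[
\Ch^j(X,i)=\bigoplus_a\Ch^{j-a}(\Spec k,i)^{\oplus r_a}.
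\]
By \cite{Qui72}, this vanishes for $i>0$ and equals $\Q^{r_j}$ for $i=0$. This proves (1).

The $\ell$-adic realization of the same decomposition gives
\[
H^{2j}(X_{\ol k},\Q_\ell(j))=\Q_\ell^{\,r_j}\oplus H^{2j}(M',\Q_\ell(j)),
\]
and the cycle class map identifies $\Ch^j(X)\otimes\Q_\ell$ with the first summand. The coarse space of $\Mb_{1,n}$ is proper and satisfies Poincar\'e duality, so the eigenvalues of Frobenius on its $H^{2j}$ have absolute value $p^j$ \cite{Del80}. As $M'$ has odd weight, the second summand vanishes. This proves (2). By Poincar\'e duality the intersection pairing on $\Ch^*(X)$ is then non-degenerate, which is Conjecture \ref{conj}(2).

Petersen \cite{Pet14} proved that the even-degree rational cohomology of $\Mb_{1,n}$ over $\CC$ is spanned by the classes of the closed strata. The stack $\Mb_{1,n}$ and the normalizations of its closed strata are smooth and proper over $\Z$. By smooth and proper base change, the same statement therefore holds for $\ell$-adic cohomology over $\ol k$. So (3) follows from (2). \qed

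\subsection{Proof of Corollary \ref{cor: global}}

By Theorem \ref{thm: main}(3) and the localization sequence, $\Ch^j(\cM_{1,n}\times_{\F_p}k)=0$ for all $n$ and all $j>0$. The stack $\cE^m$ is stratified by copies of the $\cM_{1,n}$. So its Chow ring over $k$ is spanned by the closures of these strata, which are transverse intersections of divisors $\{y_i=0\}$ and $\{y_i=y_{i'}\}$.

The generic fiber of the coarse space of $\cE^m$ over the $j$-line is $E^m/\pm1$, and its Chow group is the $(-1)$-invariant part of $\Ch^*(E^m)$. Restriction to the generic fiber is surjective on Chow groups, which gives the first assertion. The only stratum with zero-dimensional generic fiber is the zero section, which gives the second. \qed

\end{document}
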